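\documentclass[10pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{defn}{Definition}[section]
\newtheorem{theorem}[defn]{Theorem}
\newtheorem*{thm-x}{Theorem}
\newtheorem{fact}[defn]{Fact}
\newtheorem{concl}[defn]{Conclusion}
\newtheorem{conv}[defn]{Convention}
\newtheorem{claim}[defn]{Claim}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{obs}[defn]{Observation}
\newtheorem{rmk}[defn]{Remark}
\newtheorem{qst}[defn]{Question}

\newcommand{\tlf}{\trianglelefteq}
\newcommand{\xm}{\mathfrak{m}}
\newcommand{\ba}{\mathfrak{B}}
\newcommand{\de}{\mathcal{D}}
\newcommand{\mct}{\mathcal{T}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\ma}{\mathbf{a}}
\newcommand{\mb}{\mathbf{b}}
\newcommand{\mn}{\mathbf{n}}
\newcommand{\mx}{\mathbf{x}}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\rstr}{{\upharpoonright}}
\newcommand{\trg}{T_{\mathbf{rg}}}
\newcommand{\cd}{\operatorname{cd}}
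\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\br}{\vspace{2mm}}

\title[Low theories from a Ramsey point of view]{Low theories in Keisler's order \\ from a Ramsey point of view}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Malliaris and Shelah proved that the generic clique-free hypergraphs $T_{n,k}$ are incomparable in Keisler's order with the theories $T_\xm$ built from sequences of finite graphs. We extend each half of their theorem to a characterization, in ZFC. A low theory lies above $T_{n,k}$ if and only if one of its formulas codes arbitrary $(j+1)$-uniform hypergraphs, in a specific way, for some $j\leq k$. A theory lies above every $T_\xm$ if and only if it is not low. It follows that $T_{n,k}\tlf T_{n',k'}$ exactly when $k\geq k'$, and that no low theory is maximal among the low theories. This answers two of their questions.
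\end{abstract}

\maketitle

This paper concerns the low simple theories in Keisler's order $\tlf$. Two families of examples have shaped the study of this region. One consists of Hrushovski's generic $(k+1)$-uniform hypergraphs $T_{n,k}$ with no clique of size $n+1$, where $n>k\geq 2$. The other consists of the theories $T_\xm$ with which Malliaris and Shelah obtained continuum many classes \cite{MS1167}. The main theorem of \cite{MS1218} (Theorems 5.8 and 6.5 there) is that no member of one family is comparable with a member of the other. Each half of that theorem is an instance of a broader question.

\begin{qst} \label{q1}
Which theories lie above a given $T_{n,k}$?
\end{qst}

\begin{qst} \label{q2}
Which theories lie above all of the $T_\xm$?
\end{qst}

We answer the first question for low theories and the second for all theories. The first answer uses the \emph{clique dimension} $\cd(T)\in\{1,2,\dots,\infty\}$, which is defined from patterns of consistency among instances of one formula (Definition \ref{d:cd}).

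\begin{thm-x}[Theorem \ref{t:first}]
If $T$ is low, then $T_{n,k}\tlf T$ if and only if $\cd(T)\leq k$. Moreover, for each $k$ there is a regular ultrafilter which is good for precisely the low theories of clique dimension greater than $k$.
\end{thm-x}

As $\cd(T_\xm)=\infty$, this includes the statement $T_{n,k}\not\tlf T_\xm$. As $\cd(T_{n,k})=k$, it also determines the order on the first family:
\[ T_{n,k}\tlf T_{n',k'} \iff k\geq k'. \]
So the size of the forbidden clique is irrelevant, and the classes form one strictly descending chain. Question 8.3 of \cite{MS1218} asked whether these theories are incomparable with each other.

\begin{thm-x}[Theorem \ref{t:second}]
A theory lies above every $T_\xm$ if and only if it is not low.
\end{thm-x}

Thus in the statement $T_\xm\not\tlf T_{n,k}$ one may replace $T_{n,k}$ by any low theory $T$. Here $\xm$ depends on $T$, as it must, since the $T_\xm$ are themselves low. It follows that there is no maximal low theory, which answers Question 8.2 of \cite{MS1218}.

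All proofs are in ZFC. We have not been able to remove lowness from the first theorem; the obstacle is explained in \S \ref{s:open}.

The paper is arranged as follows. In \S \ref{s:earlier} we describe the results and methods on which we build. In \S \ref{s:theories} we introduce the theories and the clique dimension, and \S \ref{s:prelim} lists the facts we quote. The model theory is in \S \ref{s:arrays}, where large clique dimension is shown to imply a Ramsey property of nondividing formulas. In \S \ref{s:above} we show that small clique dimension places a theory above $T_{n,k}$. In \S \ref{s:sat} we build, for any set of low theories, a c.c.c.\ Boolean algebra with an ultrafilter which handles them all. In \S \ref{s:first} and \S \ref{s:second} we find types which this ultrafilter omits, and deduce the two theorems.

\section{Some relations to earlier work} \label{s:earlier}

The theories $T_{k+1,k}$ entered the subject in \cite{MS1050}, where Malliaris and Shelah proved that $T_{k+1,k}\not\tlf T_{k'+1,k'}$ when $k'>k+1$. Their infinite descending chain consists of disjoint unions of these theories. Ulrich \cite{U3} extended the separation to all $k'>k$, and a version for general $n$ is stated in \cite[Remark 6.7]{MS1218}. In the positive direction, Ulrich \cite{U2} isolated a pattern for which $T_{k+1,k}$ is the least theory admitting it, and his results give $T_{k+1,k}\tlf T_{n,k}$. Our Definition \ref{d:cd} uses this pattern, with indices shifted to agree with \cite{MS1218}. What \S \ref{s:above} adds are the inequalities $T_{n,k}\tlf T_{k+1,k}$ and $T_{k+2,k+1}\tlf T_{k+1,k}$.

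The closest predecessor of Theorem \ref{t:first} is also in \cite{U3}. There Ulrich builds ultrafilters which are good for the low theories having a suitable higher amalgamation property, and are not good for theories admitting one of the patterns. He conjectures that absence of the patterns is equivalent to the amalgamation property. We do not settle that conjecture. We show that absence of the patterns already suffices for the ultrafilter construction, so that it is the exact dividing line among low theories.

The construction in \S \ref{s:sat} combines known ideas. Separation of variables is from \cite{MS999}, and the method of building the algebra together with its ultrafilter is from \cite{MS1167}, \cite{MS1218}. Iterated forcing with nonforking partial types, whose roots are in \cite{Sh93}, is used in \cite{SU} and \cite{U3}. The type-definability of dividing in low theories was applied to Keisler's order in \cite{U1}, where lowness is shown to be a dividing line. The types we omit are variants of those in \cite{MS1050}, \cite{MS1218} and \cite[\S 9]{MS1167}.

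The new ingredient is the chain condition. It is modelled on the Ne\v{s}et\v{r}il--R\"odl theorem rather than on amalgamation, so that its failure produces a pattern. That failure is a form of dividing along generalized indiscernibles \cite{Scow}, \cite{CPT}, close in spirit to the shearing of \cite{MS1149}.

\setcounter{tocdepth}{1}
\tableofcontents

\section{The theories and the clique dimension} \label{s:theories}

\begin{conv}
Theories are complete and countable and have infinite models. The letters $x,y,z,a,b,c$ may denote finite tuples. A regular ultrafilter $\de$ on $\lambda$ is \emph{good for} $T$ if $M^\lambda/\de$ is $\lambda^+$-saturated for $M\models T$; by \cite{Keisler} the choice of $M$ does not matter. We write $T_1\tlf T_2$ if each regular ultrafilter good for $T_2$ is good for $T_1$. The theory of the random graph is $\trg$.
\end{conv}

We use the following standard form of Buechler's notion \cite{Buechler}.

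\begin{defn} \label{d:low}
$T$ is \emph{low} if it is simple and for each formula $\psi(x,y)$ there is $r<\omega$ such that, for every indiscernible sequence $\langle a_i:i<\omega\rangle$, if $\{\psi(x,a_i):i<r\}$ is consistent then so is $\{\psi(x,a_i):i<\omega\}$.
\end{defn}

\subsection*{The two families}
For $n>k\geq2$, $T_{n,k}$ is the model completion of the theory of a $(k+1)$-uniform hypergraph $R$ with no clique of size $n+1$.

A parameter $\xm=\xm[\bar m,\bar E,\xi]$ consists of integers $m_i$, graphs $E_i$ on $m_i=\{0,\dots,m_i-1\}$ in which loops are allowed, and a function $\xi:\omega\to2$ taking the value $1$ infinitely often. The language has a binary relation $R$, unary predicates $\mathcal Q,\mathcal P$ partitioning the universe, and a tree of unary predicates inside each of $\mathcal Q,\mathcal P$. These trees assign to each element $a$ a \emph{leaf} $\eta_a\in\prod_i m_i$. The remaining universal axioms say that $R(a,b)$ implies $a\in\mathcal Q$, $b\in\mathcal P$, and $\eta_a(i)\mathrel{E_i}\eta_b(i)$ whenever $\xi(i)=1$. The model completion is $T_\xm$.

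The requirements placed on a level $i\geq1$ in \cite[\S\S 2, 6]{MS1167} can be met in the following way. The earlier levels determine an integer $s_i\geq i$, a real $\delta_i\in(0,1)$, and a lower bound for $m_i$. It then suffices that
\begin{equation} \label{e:level}
\begin{gathered}
\text{every set of at most $s_i$ vertices has more than $s_i$ common neighbors,}\\
\text{and no set of at least $\delta_im_i$ vertices has a common neighbor.}
\end{gathered}
\end{equation}
The exact values will not matter. The theories $T_{n,k}$ and $T_\xm$ eliminate quantifiers and are simple; see \cite{Hr} and \cite[\S 2]{MS1167}.

\subsection*{The clique dimension}

\begin{defn} \label{d:cd}
Let $k\geq1$. The formula $\vp(x,y)$ has the \emph{$k$-clique property} if for every finite set $U$ and every $H\subseteq[U]^{k+1}$ there are tuples $\langle a_s:s\in[U]^k\rangle$ such that for all $E\subseteq[U]^k$,
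\[ \{\vp(x,a_s):s\in E\}\text{ is inconsistent}\iff [h]^k\subseteq E\text{ for some }h\in H. \]
The \emph{clique dimension} $\cd(T)$ is the least $k$ such that some formula of $T$ has the $k$-clique property, or $\infty$ if there is none.
\end{defn}

\begin{obs} \label{o:ip}
If $\cd(T)<\infty$ then $T$ is unstable.
\end{obs}

\begin{proof}
Let $H$ consist of disjoint sets $h_i$ ($i<q$), and pick $s_i\in[h_i]^k$. Given $J\subseteq q$, let $E$ consist of the $s_i$ for $i\in J$ and the members of $[h_i]^k\setminus\{s_i\}$ for $i\notin J$. The corresponding set of formulas is consistent, and a realization satisfies $\vp(x,a_{s_i})$ exactly for $i\in J$. So $\vp$ has the independence property.
\end{proof}

\begin{claim}[cf.\ \cite{U2}] \label{c:tnk}
Some formula of $T_{n,k}$ has the $k$-clique property.
\end{claim}

\begin{proof}
Order $U$, and let $C$ be a new set of size $n-k-1$. For $h=\{v_0<\dots<v_k\}\in H$ let $\hat h=\{(v_i,i):i\leq k\}$. On $(U\times(k+1))\cup C$, take as edges the $(k+1)$-subsets of the sets $\hat h\cup C$. This hypergraph is $n$-partite, so it embeds in a model of $T_{n,k}$. Its $n$-cliques are exactly the sets $\hat h\cup C$.

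For $s\in[U]^k$ and $l\leq k$, enumerate $s$ increasingly as $\langle v_i:i\leq k,\ i\neq l\rangle$ and let $s^l=\{(v_i,i):i\neq l\}$. Let $\vp(x,a_s)$ assert $R(x,u)$ for every $k$-subset $u$ of each $s^l\cup C$. A set of such formulas is inconsistent just when it asserts $R(x,u)$ for all $k$-subsets $u$ of some $\hat h\cup C$. For the set indexed by $E$, this means $[h]^k\subseteq E$.
\end{proof}

Lower bounds on the dimension of our examples will come from the next property.

\begin{defn}
$T$ \emph{glues $e$ types} if the following holds. Let $B_0,\dots,B_{e-1}$ be finite sets containing a set $C$. Let $p_l(x)\in S(B_l)$ be types, any two of which agree on the intersection of their domains. Suppose no $p_l$ equates a variable with an element outside $C$. Then $\bigcup_l p_l$ is consistent.
\end{defn}

\begin{claim} \label{c:glue}
$T_{n,k}$ glues $e$ types for $e\leq k$, and $T_\xm$ glues $e$ types for all $e$. These theories are low.
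\end{claim}

\begin{proof}
We may discard variables equated with elements of $C$ or with earlier variables. Extend the structure $\bigcup_lB_l$ by the entries of $x$, letting an atomic formula which involves $x$ hold just when it belongs to some $p_l$. On each $B_l\cup x$ this is the structure described by $p_l$. By quantifier elimination it is enough to check the universal axioms.

For $T_\xm$ this is immediate, since each axiom concerns at most two elements. For $T_{n,k}$, suppose $K$ is an $(n+1)$-clique. It contains an entry of $x$, and for each $l$ it contains some $b_l\notin B_l\cup x$. As $e\leq k$, some $(k+1)$-subset of $K$ contains that entry and all the $b_l$. This subset is not an edge, a contradiction.

For lowness, let $r$ exceed the length of $x$ and suppose $b$ realizes $\{\psi(x,a_i):i<r\}$. The terms of the indiscernible sequence form a $\Delta$-system, with root $C$ say, so $b$ is disjoint from $a_i\setminus C$ for some $i<r$. Copy $\tp(b/a_i)$ to each of the other terms, and glue these copies one at a time.
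\end{proof}

\section{Preliminaries} \label{s:prelim}

\subsection*{Ultrafilters}
Flexibility of an ultrafilter, introduced in \cite{Ma1}, will be used only through the next two facts.

\begin{fact} \label{f:uf}
Let $\de$ be a regular ultrafilter.
\begin{enumerate}
\item If $\de$ is good for an unstable theory, it is good for $\trg$. If $\de$ is good for a theory which is not low, it is flexible. $($See \cite{Ma1}, \cite{Ma2}.$)$
\item If $\de$ is flexible and good for $\trg$, it is good for every $T_\xm$. $($See \cite[Corollary 5.4]{MS1206} and \cite[\S 9]{MS1218}.$)$
\end{enumerate}
\end{fact}

\begin{defn}
Fix $\lambda$, and let $\de_*$ be an ultrafilter on a Boolean algebra $\ba$. A \emph{$T$-problem} consists of
\begin{enumerate}
\item a homomorphism $\chi\mapsto\|\chi\|$ into $\ba$ from the algebra of formulas modulo $T$ in the variables $\bar y=\langle y_i:i<\lambda\rangle$, and
\item formulas $\vp_\alpha(x,\bar y)$, $\alpha<\lambda$, such that $\|\exists x\,\vp_u\|\in\de_*$ for all finite $u\subseteq\lambda$, where $\vp_u=\bigwedge_{\alpha\in u}\vp_\alpha$.
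\end{enumerate}
A \emph{solution} is a sequence of elements $\mb_\alpha\in\de_*$ with $\bigcap_{\alpha\in u}\mb_\alpha\leq\|\exists x\,\vp_u\|$ for all finite $u$.
\end{defn}

\begin{fact}[Separation of variables] \label{f:sep}
Let $\ba$ be a complete c.c.c.\ Boolean algebra of size at most $2^\lambda$. There is a surjective homomorphism $\jj:\mathcal P(\lambda)\to\ba$ such that, for each ultrafilter $\de_*$ on $\ba$, the ultrafilter $\de=\jj^{-1}(\de_*)$ is regular and satisfies:
\begin{enumerate}
\item if every $T$-problem has a solution, then $\de$ is good for $T$ \cite{MS999};
\item if $\lambda>\aleph_1$ and $\de_*$ is not $\aleph_1$-complete, then $\de$ is not flexible \cite[Theorem 7.3]{MS1218}.
\end{enumerate}
\end{fact}

To match (1) with the language of \cite{MS999}, note that a type over parameters $\bar a$ in $M^\lambda/\de$ gives a problem by setting $\|\chi\|=\jj(\{t:M\models\chi(\bar a[t])\})$. A solution is then a multiplicative refinement of the possibility pattern of the type.

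\subsection*{Dividing}
We use the basic theory of forking in simple theories \cite{Wagner}. Forking equals dividing, and each complete type does not fork over some countable subset of its domain. We also need Kim's lemma and the chain condition; for the latter see also \cite{BYC}.

\begin{fact} \label{f:simple}
Let $T$ be simple and let $\langle a_i:i<\omega\rangle$ be indiscernible over $c$.
\begin{enumerate}
\item If $\psi(x,a_0)$ divides over $c$ and the sequence is a Morley sequence over $c$, then $\{\psi(x,a_i):i<\omega\}$ is inconsistent.
\item If $\psi(x,a_0)$ does not divide over $c$, then no conjunction $\bigwedge_{i<j}\psi(x,a_i)$ divides over $c$.
\end{enumerate}
\end{fact}

\begin{defn}
A \emph{certificate} is a pair of formulas $(\psi(x,y),\vt(y,z))$ such that whenever $\vt(a,c)$ holds, $\psi(x,a)$ does not divide over $c$.
\end{defn}

\begin{obs} \label{o:cert}
Let $T$ be low. The condition ``$\psi(x,a)$ divides over $c$'' is type-definable in $(a,c)$. If $\psi(x,a)$ does not divide over a set $C$, then $\vt(a,c)$ holds for some certificate $(\psi,\vt)$ and some finite tuple $c$ from $C$.
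\end{obs}

\begin{proof}
With $r$ as in \ref{d:low}, dividing over $C$ means that $a$ begins a $C$-indiscernible sequence whose first $r$ instances of $\psi$ are inconsistent. Both statements follow by compactness.
\end{proof}

\subsection*{Partition theorems}
An \emph{$e$-box} is a product $V=V_0\times\dots\times V_{e-1}$ of nonempty linear orders, its \emph{sides}. We call the elements of $V$ \emph{cells} and the indices $l<e$ \emph{directions}. A \emph{sub-box} is a product of nonempty subsets of the sides. A \emph{slice} is a sub-box obtained by fixing one coordinate. The \emph{shape} of a finite box is the sequence of sizes of its sides. Two finite boxes of the same shape are identified through the order isomorphisms of their sides. A box has \emph{size $\kappa$} if each side has order type $\kappa$.

\begin{defn}
An \emph{$e$-array} is a pair $A=(V,X)$, where $V$ is an $e$-box and $X\subseteq V$. Cells in $X$ are \emph{filled}, and the others are \emph{holes}. A \emph{copy} of $A$ in another array is a sub-box on which the induced array is isomorphic to $A$. We write $K_e$ for the array on $\{0,1\}^e$ whose only hole is $(1,\dots,1)$.
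\end{defn}

So an array is an ordered partite hypergraph. Note that copies must preserve holes as well as filled cells.

\begin{fact}[Ne\v{s}et\v{r}il--R\"odl \cite{NR}; for the partite form see \cite{CPT}] \label{f:nr}
For finite $e$-arrays $S$ and $A$ there is a finite $e$-array $A'$ such that every $2$-coloring of the copies of $S$ in $A'$ is constant on those lying in some copy of $A$.
\end{fact}

\begin{obs} \label{o:mark}
Given finite $e$-arrays $A$ and $S_i,S'_i$ $(i<q)$, there is a finite $e$-array $A'$ with the following property. Suppose some sub-boxes of $A'$ are marked, so that each copy of $S'_i$ contains a marked copy of $S_i$. Then in some copy of $A$, all copies of all the $S_i$ are marked.
\end{obs}

\begin{proof}
Let $A^+$ contain copies of $A$ and of every $S'_i$. Applying \ref{f:nr} $q$ times, choose $A'$ so that for any marking there is a copy of $A^+$ in which, for each $i$, either all copies of $S_i$ are marked or none are. The copy of $S'_i$ excludes the second possibility.
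\end{proof}

Let $\mathbb A_e$ be the Fra\"\i ss\'e limit of the finite $e$-arrays; it embeds all countable $e$-arrays. A \emph{face} is a cell with one coordinate deleted. Consider a family of tuples indexed by the filled cells, or by the faces, of $\mathbb A_e$. It is \emph{indiscernible over $c$} if the type over $c$ of its restriction to a finite sub-box depends only on the array induced there. Suppose we impose type-definable conditions on such restrictions, the same conditions on isomorphic sub-boxes. By \ref{f:nr} and compactness, if they can be met on every finite array, then they can be met by an indiscernible family.

\begin{fact}[Erd\H{o}s--Rado \cite{EHMR}] \label{f:er}
For infinite $\kappa$ we have $\beth_j(\kappa)^+\to(\kappa^+)^{j+1}_\kappa$. Hence for all finite $e,j,m$ there is a finite $n$ with the following property. If the sub-boxes with sides of size at most $j$ in an $e$-box of size $\beth_n$ are colored with finitely many colors, then in some sub-box of size $\beth_m$ the color depends only on the shape.
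\end{fact}

For the second statement, identify all the sides with $\beth_n$, read an increasing $ej$-tuple as a box by cutting it into $e$ blocks, and cut a homogeneous set into $e$ intervals.

\section{Arrays of formulas} \label{s:arrays}

We first finish computing the dimension of the examples.

\begin{claim} \label{c:noclique}
If $e\geq2$ and $T$ glues $e$ types, then no formula has the $(e-1)$-clique property.
\end{claim}

\begin{proof}
Suppose $\vp$ has it. Regard the holes of $\mathbb A_e$ as an $e$-uniform hypergraph on the disjoint union of the sides. We obtain an indiscernible family $\langle a_s\rangle$, indexed by the faces, such that a set of formulas $\vp(x,a_s)$ is inconsistent just when it includes all faces of some hole. For a cell $w$, write $a_{w,l}$ for the tuple attached to the face omitting $w_l$, and let $\partial w=\langle a_{w,l}:l<e\rangle$.

In a sub-box without holes, take infinitely many cells increasing in every coordinate, and let $b$ satisfy $\vp(x,a_s)$ for all their faces $s$. For two of these cells, $u$ below $u'$, the entries of $b$ satisfy the same equalities with $\partial u$ as with $\partial u'$. Let $C$ be the set of entries of $\partial u$. Then any entry of $b$ which occurs in $\partial u'$ belongs to $C$.

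Choose $w$ above $u$ so that $w$ is the only hole in the box spanned by $u$ and $w$. Let $B_l=C\cup a_{w,l}$. By indiscernibility, the map $f_l$ on $B_l$ which fixes $C$ and sends $a_{w,l}$ to $a_{u',l}$ is elementary.

We check that $f_l$ and $f_{l'}$ agree on $B_l\cap B_{l'}$ for $l\neq l'$. Suppose the $i$th entry of $a_{w,l}$ equals the $i'$th entry of $a_{w,l'}$. The same equality then holds at every hole. Consider a box with two points in directions $l,l'$ and one in each other direction, having three holes and one filled cell. By transitivity, the equalities at the three holes imply the equality at the filled cell. So it holds at $u'$, as required.

Let $p_l$ be the pullback of $\tp(b/f_l[B_l])$ along $f_l$. These types can be glued, so $\{\vp(x,a_{w,l}):l<e\}$ is consistent. But $w$ is a hole.
\end{proof}

\begin{concl} \label{c:dims}
$\cd(T_{n,k})=k$ and $\cd(T_\xm)=\infty$.
\end{concl}

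\begin{proof}
Combine \ref{c:tnk}, \ref{c:glue} and \ref{c:noclique}.
\end{proof}

The next property is the source of our chain conditions.

\begin{defn} \label{d:tame}
A low theory is \emph{$e$-tame} if for every certificate $(\psi,\vt)$ and every finite $e$-array $A$ there is a finite $e$-array $A'=(V',X')$ with the following property. Whenever $\vt(a_w,c)$ holds for all $w\in X'$, there is a copy $(V,X)$ of $A$ in $A'$ such that $\bigwedge_{w\in X}\psi(x,a_w)$ does not divide over $c$.
\end{defn}

\begin{lemma} \label{l:tame}
A low theory $T$ is $e$-tame for every finite $e$ with $1\leq e\leq\cd(T)$.
\end{lemma}

\begin{proof}
Let $e\geq1$ be least such that $T$ is not $e$-tame. We show that $e\geq2$ and that some formula has the $(e-1)$-clique property.

Let $(\psi,\vt)$ and $A$ witness the failure. As dividing is type-definable, there are $c$ and a family $\langle a_w\rangle$, indexed by the filled cells of $\mathbb A_e$ and indiscernible over $c$, such that $\vt(a_w,c)$ always holds and the conjunction over each copy of $A$ divides over $c$.

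Given a finite array $(V,X)$ and $Y\subseteq X$, embed the array in $\mathbb A_e$, and call $Y$ \emph{free} in $(V,X)$ if $\psi_Y:=\bigwedge_{w\in Y}\psi(x,a_w)$ does not divide over $c$. This does not depend on the embedding. Singletons are free, subsets of free sets are free, and some set is not free.

\br\noindent\emph{Step 1: Duplicating points.} Let $\rho:\tilde V\to V$ be a product of weakly increasing surjections between the sides of two finite boxes. We claim that if $Y$ is free in $(V,X)$, then $\rho^{-1}Y$ is free in $(\tilde V,\rho^{-1}X)$.

It suffices to treat the case where a single point of one side is duplicated. Replace that point by $\omega$ consecutive duplicates, and embed the resulting array in $\mathbb A_e$. Each duplicate determines a copy of $Y$, and the parameters of these copies form a $c$-indiscernible sequence. Now apply \ref{f:simple}(2).

In particular, in an array without holes every set is free. If $e=1$, each nonempty $Y$ is itself a sub-box without holes. Hence $e\geq2$.

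\br\noindent\emph{Step 2: Changing a cell with an unused face.} Let $w$ be a hole of $(V,X)$, let $Z\subseteq X$, and let $l_*<e$. Suppose that every cell of $Z$ differs from $w$ in some direction other than $l_*$. We claim that $Z$ is free in $(V,X)$ if and only if it is free in $(V,X\cup\{w\})$.

Suppose that $Z$ is free in one of these arrays, $A^+$, and not in the other, $A^-$. Let $(W',X')$ be any finite $(e-1)$-array, with sides $W'_l$ indexed by $l\neq l_*$. Form $\tilde V$ from $V$ by replacing the point $w_l$ with the interval $W'_l$ for each $l\neq l_*$. For $u\in W'$ let $\iota_u:V\to\tilde V$ be the embedding which substitutes $u_l$ for $w_l$. Make $\tilde V$ an array so that $\iota_u$ embeds $A^+$ when $u\in X'$ and embeds $A^-$ otherwise. This is possible because $A^+$ and $A^-$ differ only at $w$, and the cells $\iota_u(w)$ are distinct.

The formulas $\psi_{\iota_u[Z]}$ for $u\in X'$ do not divide over $c$. Their parameters all have the same type over $c$, and this type does not depend on $(W',X')$. So a single certificate, with parameter $c$, applies to all of them.

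Now take any copy of $K_{e-1}$ in $(W',X')$, and let $u$ be its hole. Each $z\in Z$ has $z_l\neq w_l$ for some $l\neq l_*$. Then $\iota_u(z)=\iota_{u'}(z)$, where $u'$ is the filled cell of the copy which differs from $u$ only in direction $l$. So the conjunction of the $\psi_{\iota_{u'}[Z]}$ over the filled cells $u'$ of the copy implies $\psi_{\iota_u[Z]}$, and therefore divides over $c$. Since $(W',X')$ was arbitrary, $T$ is not $(e-1)$-tame. This contradicts the choice of $e$.

\br\noindent\emph{Step 3: Coding a hypergraph.} Choose a set $Y$ which is not free in a finite array $(V,X)$ having as few holes as possible. By Step 1 there is a hole $w$, and by minimality $Y$ is free in $(V,X\cup\{w\})$. Let $Y_l=\{y\in Y:y_l\neq w_l\}$, so that $Y=\bigcup_{l<e}Y_l$.

Let $U$ be a nonempty finite ordered set and let $H\subseteq[U]^e$. Identify members of $H$ with increasing tuples. Form $\tilde V$ by replacing each of the $e$ points $w_l$ with a copy of $U$. Let $\rho:\tilde V\to V$ be the collapsing map, and for $u\in U^e$ let $\iota_u:V\to\tilde V$ substitute $u_l$ for $w_l$. Put
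\[ \tilde X=\rho^{-1}(X\cup\{w\})\setminus\{\iota_h(w):h\in H\}. \]
The set $\iota_u[Y_l]$ does not depend on $u_l$. For $s\in[U]^{e-1}$, let $Z_{s,l}$ be this set when $\langle u_i:i\neq l\rangle$ enumerates $s$ increasingly. Let $Z_s=\bigcup_{l<e}Z_{s,l}$, and for $E\subseteq[U]^{e-1}$ let $Z_E=\bigcup_{s\in E}Z_s$. We claim that
\begin{equation} \label{e:code}
Z_E\text{ is free in }(\tilde V,\tilde X)\iff\text{no $h\in H$ has }[h]^{e-1}\subseteq E.
\end{equation}

If $[h]^{e-1}\subseteq E$, then $Z_E$ contains $\iota_h[Y]$. This is not free, since $\iota_h$ embeds $(V,X)$.

Conversely, assume the right side. By Step 1, $Z_E\subseteq\rho^{-1}Y$ is free in the array $(\tilde V,\rho^{-1}(X\cup\{w\}))$. We turn the cells $\iota_h(w)$ into holes one at a time. Given $h$, choose $l_*$ with $h\setminus\{h_{l_*}\}\notin E$. Suppose a cell of $Z_{s,l}$ agrees with $\iota_h(w)$ outside direction $l_*$. Its image under $\rho$ lies in $Y_l$ and agrees with $w$ outside direction $l_*$. Hence $l=l_*$, and then $s=h\setminus\{h_{l_*}\}$. So $Z_E$ has no such cell, and by Step 2 it remains free when $\iota_h(w)$ becomes a hole. This proves (\ref{e:code}).

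\br\noindent\emph{Step 4: From dividing to inconsistency.} Embed $(\tilde V,\tilde X)$ in $\mathbb A_e$ and write $\psi_{Z_s}$ as $\Psi(x,b_s)$. Here $\Psi$ is a conjunction of $\sum_l|Y_l|$ instances of $\psi$, so it does not depend on $U$ or $H$. Let $r$ be given by \ref{d:low} for the conjunction of $e$ instances of $\Psi$. Let $\langle\bar b^i:i<\omega\rangle$ be a Morley sequence over $c$ in the type of $\bar b=\langle b_s:s\in[U]^{e-1}\rangle$, and consider the formulas
\[ \bigwedge_{i<r}\Psi(x,b^i_s)\qquad(s\in[U]^{e-1}). \]
If $Z_E$ is free, those with $s\in E$ are jointly consistent, by the definition of dividing. If $h\in H$, those with $s\in[h]^{e-1}$ are jointly inconsistent, by (\ref{e:code}), \ref{f:simple}(1) and the choice of $r$. So $\bigwedge_{i<r}\Psi(x,y^i)$ has the $(e-1)$-clique property.
\end{proof}

\section{Comparing hypergraph problems} \label{s:above}

In this section $\de$ is any regular ultrafilter on $\lambda$, and $\NN^*=\NN^\lambda/\de$. A subset of $[\NN^*]^m$ is \emph{internal} if it is an ultraproduct of subsets of $[\NN]^m$. By regularity, each subset of $\NN^*$ of size at most $\lambda$ lies in an ultraproduct of finite sets.

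\begin{defn}
For $m>k\geq1$, $\Ext(m,k)$ is the following statement. Suppose $H\subseteq[\NN^*]^m$ is internal, $B\subseteq\NN^*$ has size at most $\lambda$, and $[B]^m\cap H=\emptyset$. Then there is an internal $G$ with $[B]^k\subseteq G\subseteq[\NN^*]^k$ such that no $h\in H$ has $[h]^k\subseteq G$.
\end{defn}

\begin{claim} \label{c:ext1}
If $\de$ is good for a theory in which some formula has the $k$-clique property, then $\Ext(k+1,k)$ holds.
\end{claim}

\begin{proof}
Let $M$ be a model of the theory and $\vp$ the formula. Cover $B$ by $U=\prod_tU_t/\de$ with each $U_t$ finite. Apply \ref{d:cd} in $M$ to each hypergraph $(U_t,H_t\cap[U_t]^{k+1})$. This gives an internal family $\langle a_s:s\in[U]^k\rangle$ in $M^\lambda/\de$. By \L o\'s's theorem $\{\vp(x,a_s):s\in[B]^k\}$ is finitely satisfiable, so it has a realization $b$. Let $G=\{s\in[U]^k:\vp(b,a_s)\}$.
\end{proof}

\begin{claim} \label{c:ext2}
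$\Ext(j+1,j)$ implies $\Ext(n,k)$ whenever $n>k\geq j$.
\end{claim}

\begin{proof}
We first show that $\Ext(m+1,m)$ implies $\Ext(m+2,m+1)$. Let $H\subseteq[\NN^*]^{m+2}$ and $B$ be given. For a finite nonempty $s\subseteq\NN^*$ let $s'=\{\min s\}\times(s\setminus\{\min s\})$. A pairing function lets us apply $\Ext(m+1,m)$ in $\NN^*\times\NN^*$, to the hypergraph $\{h':h\in H\}$ and the set $B\times B$. Call the result $G'$, and let
\[ G=\{s\in[\NN^*]^{m+1}:s'\in G'\}. \]
Then $[B]^{m+1}\subseteq G$. If $h\in H$ and $[h]^{m+1}\subseteq G$, then looking at the subsets which contain $\min h$ we get $[h']^m\subseteq G'$, which is impossible.

Next, $\Ext(m+1,m)$ and $\Ext(m,k)$ together imply $\Ext(m+1,k)$. Given $H\subseteq[\NN^*]^{m+1}$ and $B$, the former provides $G_1\supseteq[B]^m$. Apply the latter to $[\NN^*]^m\setminus G_1$ and $B$, obtaining $G\supseteq[B]^k$. If $|h|=m+1$ and $[h]^k\subseteq G$, then $[h]^m\subseteq G_1$, so $h\notin H$.

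The claim follows from these two implications by induction.
\end{proof}

\begin{claim} \label{c:ext3}
If $\de$ is good for $\trg$ and $\Ext(n,k)$ holds, then $\de$ is good for $T_{n,k}$.
\end{claim}

\begin{proof}
Let $M\models T_{n,k}$ have universe $\NN$. Let $p(x)$ be a nonalgebraic complete $1$-type over $B\subseteq\NN^*$, where $|B|\leq\lambda$, and let $E=\{s\in[B]^k:R(x,s)\in p\}$. Goodness for $\trg$ implies that any two disjoint subsets of $\NN^*$ of size at most $\lambda$ are separated by an internal set. Coding $k$-sets by integers, we find an internal $E^*\subseteq[\NN^*]^k$ with $E^*\cap[B]^k=E$.

Let $H$ be the internal set of $R$-cliques $h$ of size $n$ with $[h]^k\subseteq E^*$. As $p$ is consistent, $[B]^n\cap H=\emptyset$. Let $G$ be given by $\Ext(n,k)$, and cover $B$ by an ultraproduct $U$ of finite sets. No $n$-clique has all its $k$-subsets in $G\cap E^*$. So the extension axioms, applied at almost every index, give $b\notin U$ such that for $s\in[U]^k$, $R(b,s)$ holds exactly when $s\in G\cap E^*$. This $b$ realizes $p$.
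\end{proof}

\begin{concl} \label{c:above}
For any theory $T$ and any $n>k\geq2$, if $\cd(T)\leq k$ then $T_{n,k}\tlf T$.
\end{concl}

\begin{proof}
An ultrafilter good for $T$ is good for $\trg$ by \ref{o:ip} and \ref{f:uf}(1). Now apply the three preceding claims.
\end{proof}

\section{Saturation for low theories} \label{s:sat}

\begin{conv} \label{conv:T}
Fix an uncountable cardinal $\lambda$ and a nonempty set $\mct$ of at most continuum many low theories.
\end{conv}

We define a finite support iteration $\langle\mathbb P_\zeta,\dot{\mathbb Q}_\zeta:\zeta<2^\lambda\rangle$. For $1\leq\zeta\leq2^\lambda$, let $\ba_\zeta$ be the completion of $\mathbb P_\zeta$. Along with the iteration we choose an increasing chain of ultrafilters $\de_\zeta$ on $\ba_\zeta$. At limits, $\de_\zeta$ is any ultrafilter extending the earlier ones.

\subsection*{The first step}
Let $\Lambda$ be the disjoint union of $[\lambda]^{<\aleph_0}$, $\omega_1\times\omega$ and a point $*$. Let $\mathbb Q_0$ consist of the finite partial functions from $\Lambda$ to $\omega$, and write $\mx_{z,v}\in\ba_1$ for the condition $\{(z,v)\}$. Let $\de_1$ contain $\mx_{z,0}$ for every $z\neq *$, and the complement of $\mx_{*,v}$ for every $v$. No extension of $\de_1$ is then $\aleph_1$-complete.

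\subsection*{Later steps}
At stage $\zeta\geq1$ we are handed some $T\in\mct$ and a $T$-problem in $(\ba_\zeta,\de_\zeta)$. Let $\bar a=\langle a_i:i<\lambda\rangle$ realize the complete type $\{\chi:\|\chi\|\in\de_\zeta\}$. The set $\{\vp_\alpha(x,\bar a):\alpha<\lambda\}$ is consistent. So for some countable $J\subseteq\lambda$ it does not fork over $\{a_i:i\in J\}$.

For finite $u\subseteq\lambda$, let $\bar y_u$ list the variables $y_i$ which occur in $\vp_u$. A \emph{label} is a triple $\ell=(\psi,\vt,\bar z)$, where $(\psi,\vt)$ is a certificate and $\bar z$ is a finite tuple from $\{y_i:i\in J\}$. There are countably many labels, and we number them by natural numbers. We say $\ell$ is a label \emph{for $u$} if $\vp_u$ is $\psi(x,\bar y_u)$. Define
\[ \mn_{u,\ell}=\|\vt(\bar y_u,\bar z)\|,\qquad \mn_u=\bigcup\{\mn_{u,\ell}:\ell\text{ is a label for }u\}. \]
Then $\mn_u\leq\|\exists x\,\vp_u\|$. By \ref{o:cert} and the choice of $J$, also $\mn_u\in\de_\zeta$.

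\begin{obs} \label{o:n}
Suppose that in every realization of the formula $\chi(\bar y)$, at least one of $\vp_{u_0},\dots,\vp_{u_{q-1}}$ does not divide over the entries indexed by $J$. Then $\|\chi\|\leq\bigcup_{j<q}\mn_{u_j}$.
\end{obs}

\begin{proof}
By \ref{o:cert} and compactness, $\chi$ implies a finite disjunction of formulas $\vt(\bar y_{u_j},\bar z)$ coming from labels for the $u_j$.
\end{proof}

In particular $\mn_\emptyset=1$, and $u\subseteq u'$ implies $\mn_{u'}\leq\mn_u$. Let $\dot{\mathbb Q}_\zeta$ name the set of finite $u\subseteq\lambda$ for which $\mn_u$ belongs to the generic filter, ordered by reverse inclusion. Let $\mb_\alpha\in\ba_{\zeta+1}$ be the truth value of ``$\{\alpha\}$ belongs to the generic filter on $\dot{\mathbb Q}_\zeta$.''

The least element of $\ba_\zeta$ above $\bigcap_{\alpha\in u}\mb_\alpha$ is $\mn_u$, which lies in $\de_\zeta$. So we may choose $\de_{\zeta+1}$ to contain $\de_\zeta$ and every $\mb_\alpha$. The $\mb_\alpha$ then solve the problem.

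\subsection*{Chain conditions}
Call a condition $p$ \emph{labelled} if, for each $\zeta\geq1$ in its support, $p(\zeta)$ is an actual finite set $u$, given together with a label $\ell$ for $u$ such that $p\rstr\zeta\leq\mn_{u,\ell}$. The labelled conditions are dense, by induction on the maximum of the support. From now on all conditions are labelled, and we regard them as elements of the Boolean algebras.

\begin{conv}
For an indexed family of conditions $p_w$, let $p_X=\bigcap_{w\in X}p_w$. Let $\pi_\beta(\ma)$ be the least element of $\ba_\beta$ above $\ma$.
\end{conv}

Thus $\pi_\beta(p)=p\rstr\beta$, the map $\pi_\beta$ preserves unions, and $\pi_\beta(\ma)$ decreases as $\beta$ grows. If $\ma\in\ba_\beta$, then $\pi_\beta(\ma\cap\mb)=\ma\cap\pi_\beta(\mb)$.

For each $T\in\mct$ and each certificate of $T$, use Lemma \ref{l:tame} to fix a function $\Phi:A\mapsto A'$ witnessing $e$-tameness for all finite $e$ with $1\leq e\leq\cd(T)$. Write $\Phi_{\zeta,\ell}$ for the function belonging to the label $\ell$ at stage $\zeta$. Suppose $(V',X')=\Phi_{\zeta,\ell}(A)$, and $\ell$ is a label for $u_w$ for each $w\in X'$. Writing $u_X=\bigcup_{w\in X}u_w$, Observation \ref{o:n} gives
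\begin{equation} \label{e:step}
\bigcap_{w\in X'}\mn_{u_w,\ell}\ \leq\ \bigcup\{\mn_{u_X}:(V,X)\text{ is a copy of $A$ in }(V',X')\}.
\end{equation}
Let $F_{\zeta,\ell}(j)$ be the number of filled cells in $\Phi_{\zeta,\ell}(A)$ when $A$ is the $1$-array with $j$ cells, all filled.

\begin{claim} \label{c:rate}
Let $\langle p_\alpha:\alpha<\omega_1\rangle$ be conditions. There are an uncountable $S\subseteq\omega_1$ and a finite composition $F$ of functions $F_{\zeta,\ell}$ such that:
\begin{enumerate}
\item the functions $p_\alpha(0)$, for $\alpha\in S$, are pairwise compatible;
\item if $j\geq1$, $u\in[S]^{F(j)}$, and $\ma\in\ba_1$ is nonzero and below every $p_\alpha(0)$ with $\alpha\in u$, then $\ma\cap p_v>0$ for some $v\in[u]^j$.
\end{enumerate}
In particular, each $\ba_\zeta$ has the c.c.c.
\end{claim}

\begin{proof}
By the $\Delta$-system lemma choose $S$ so that (1) holds, the supports with $0$ removed form a $\Delta$-system with root $\zeta_1<\dots<\zeta_r$, and the label $\ell_i$ at $\zeta_i$ is constant. Let $F=F_{\zeta_1,\ell_1}\circ\dots\circ F_{\zeta_r,\ell_r}$.

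Starting from $\ma$, we build a common extension by moving up through the supports. Outside the root the supports are disjoint, so there is no obstruction. At $\zeta_i$, the condition built so far lies below $\mn_{p_\alpha(\zeta_i),\ell_i}$ for all remaining $\alpha$. If $F_{\zeta_i,\ell_i}(j')$ indices remain, then by (\ref{e:step}) we can strengthen it to force $j'$ of the $p_\alpha(\zeta_i)$ to have a common extension. We keep those $j'$ indices and continue. At the end $j$ indices remain.
\end{proof}

It follows that each $\ba_\zeta$ has size at most $2^\lambda$ and carries at most $2^\lambda$ problems. Let $(\ba,\de_*)$ be the final pair. Since $2^\lambda$ has cofinality greater than $\lambda$, every problem in $(\ba,\de_*)$ is already a problem at an earlier stage. So the usual bookkeeping ensures that all $T$-problems with $T\in\mct$ are solved. Take $\jj$ from \ref{f:sep}, and let $\de_\mct=\jj^{-1}(\de_*)$.

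\begin{concl} \label{c:sat}
$\de_\mct$ is a regular ultrafilter on $\lambda$ which is good for every $T\in\mct$. If $\lambda>\aleph_1$, it is good only for low theories.
\end{concl}

\begin{proof}
By \ref{f:sep} and \ref{f:uf}(1).
\end{proof}

\section{First direction} \label{s:first}

\begin{conv} \label{conv:k}
Until Theorem \ref{t:first}, fix $k\geq1$ and assume that $\cd(T)>k$ for all $T\in\mct$. So $(\ref{e:step})$ is available for $e$-arrays with $1\leq e\leq k+1$.
\end{conv}

We need a version of (\ref{e:step}) for the whole iteration. A $\Delta$-system argument no longer suffices, because a coordinate of the iteration may be shared by the conditions in one slice of a box and by no others. We deal with this by showing that different slices behave independently.

\begin{defn}
Let $\beta\geq1$. The \emph{profile} of a condition above $\beta$ is the sequence of pairs $(\ell,\Phi_{\zeta,\ell})$, where $\zeta\geq\beta$ runs increasingly through its support and $\ell<\omega$ is its label at $\zeta$. A \emph{family over $\beta$ with profile $\tau$} is a family of conditions $\langle p_w:w\in W\rangle$, indexed by a box, all with profile $\tau$ above $\beta$.

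Let $A$ and $A'=(V',X')$ be finite arrays. A sub-box of $W$ of the shape of $V'$, which we identify with $V'$, \emph{reduces $A'$ to $A$} if
\begin{equation} \label{e:reduce}
\bigcap_{w\in X'}p_w\rstr\beta\ \leq\ \bigcup\{\pi_\beta(p_X):(V,X)\text{ is a copy of $A$ in }A'\}.
\end{equation}
Write $A'\to_\tau A$ if for each $m<\omega$ there is $n<\omega$ such that the following holds. Every family with profile $\tau$, over any $\beta$, on a box of size $\beth_n$, has a sub-box of size $\beth_m$ in which all sub-boxes of the shape of $V'$ reduce $A'$ to $A$.
\end{defn}

\begin{lemma} \label{l:main}
Let $e\leq k+1$. For every profile $\tau$ and every finite $e$-array $A$, there is a finite $e$-array $A'$ with $A'\to_\tau A$.
\end{lemma}

\begin{proof}
We use induction on $e$, and for fixed $e$ on the length $r$ of $\tau$. If $r=0$, or if $e=0$ (so that a box is a single cell), take $A'=A$.

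Otherwise, consider a family $\langle p_w:w\in W\rangle$ over $\beta$. We will shrink $W$ a bounded number of times, using \ref{f:er} or the inductive hypothesis, and always keeping its size at least $\beth_2$. So $n$ can be computed backwards from $m$. After the first shrinking, one of finitely many cases will hold. For each case we give an array which works in that case and depends only on $\tau$, $A$ and the case. Any array containing copies of all of these will serve as $A'$.

Let $\zeta_0(w)<\dots<\zeta_{r-1}(w)$ list the support of $p_w$ from $\beta$ on. The \emph{relative position} of two cells $w,w'$ records, for each $l$, whether $w_l$ is less than, equal to, or greater than $w'_l$. Shrink $W$ so that the order relation between $\zeta_i(w)$ and $\zeta_{i'}(w')$ depends only on $i,i'$ and the relative position of $w,w'$. We claim that one of the following holds.
\begin{enumerate}
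\item $r=1$ and $\zeta_0$ is constant.
\item For some $i$ with $0<i<r$, and some $\gamma$, we have $\zeta_{i-1}(w)<\gamma\leq\zeta_i(w)$ for all $w$.
\item For some direction $l$, $w_l<w'_l$ implies $\zeta_{r-1}(w)<\zeta_0(w')$.
\end{enumerate}
This is an instance of the familiar lexicographic behavior of homogeneous orderings of products, but we give the argument. If $\zeta_0$ is constant, we have (1), or (2) with $i=1$. Assume it is not constant.

Say that a set $D$ of directions \emph{dominates} if $\zeta_0(w)<\zeta_0(w')$ whenever $w_l<w'_l$ for all $l\in D$. The set of all directions dominates. Indeed, raising every coordinate cannot lower $\zeta_0$, since the ordinals are well ordered. Nor can it preserve $\zeta_0$, since any two cells lie below a third and $\zeta_0$ would be constant.

If $D_1,D_2$ are disjoint and neither dominates, then their union does not dominate. To see this, identify an initial segment of each side with $\omega$. For $j=1,2$ there is a vector $v_j\in\mathbb Z^e$, equal to $2$ on $D_j$ and of absolute value at most $1$ elsewhere, such that translation by $v_j$ does not raise $\zeta_0$. Then neither does translation by $v_1+v_2$, which is positive on $D_1\cup D_2$. It follows that some single direction $l$ dominates.

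Call $i<r$ \emph{high} if $\zeta_i(w)>\zeta_0(w')$ for all $w,w'$. We check that if $i$ is not high, then
\begin{equation} \label{e:nothigh}
w_l<w'_l\ \text{ implies }\ \zeta_i(w)<\zeta_0(w').
\end{equation}
Some pair of cells has $\zeta_i(w)\leq\zeta_0(w')$. Taking a cell above both and using homogeneity, we see that $\zeta_i(w)<\zeta_0(w'')$ whenever $w''$ exceeds $w$ in every coordinate. In proving (\ref{e:nothigh}) we may assume, by homogeneity, that some point lies between $w_l$ and $w'_l$. Choose $w''$ exceeding $w$ in every coordinate, with $w''_l<w'_l$. Then $\zeta_i(w)<\zeta_0(w'')<\zeta_0(w')$.

If $r-1$ is not high, (\ref{e:nothigh}) gives (3). Otherwise let $i$ be the least high index. Then $i>0$, and (\ref{e:nothigh}) for $i-1$ gives (2) with $\gamma=\min_w\zeta_i(w)$.

\br\noindent\underline{Case 1.} Let $\zeta$ be the constant value, and let $(\ell,\Phi)$ be the only term of $\tau$. Take $A'=\Phi(A)$ and put $u_w=p_w(\zeta)$. We have $p_w\rstr\beta=p_w\rstr\zeta\leq\mn_{u_w,\ell}$, and
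\[ \mn_{u_X}\cap\bigcap_{w\in X}p_w\rstr\zeta=\pi_\zeta(p_X)\leq\pi_\beta(p_X). \]
So (\ref{e:reduce}) follows from (\ref{e:step}).

\br\noindent\underline{Case 2.} Write $\tau=\tau_0{}^\frown\tau_1$, where $\tau_0$ has length $i$. By induction choose $A''\to_{\tau_1}A$ and $A'\to_{\tau_0}A''$. Shrink $W$ as these relations allow, for the family $\langle p_w\rangle$ over $\gamma$ and for the family $\langle p_w\rstr\gamma\rangle$ over $\beta$. Let $X''$ and $X$ range over the sets of filled cells of copies of $A''$ and $A$ in $A'$. Then
\[ \bigcap_{w\in X'}p_w\rstr\beta\ \leq\ \bigcup_{X''}\pi_\beta\Big(\bigcap_{w\in X''}p_w\rstr\gamma\Big)\ \leq\ \bigcup_X\pi_\beta(\pi_\gamma(p_X))\ =\ \bigcup_X\pi_\beta(p_X). \]

\br\noindent\underline{Case 3.} All slices in this case are obtained by fixing coordinate $l$. Let $S_0,\dots,S_{q-1}$ be the slices of $A$. By induction on $e$, choose $(e-1)$-arrays $S'_i\to_\tau S_i$. View the $S_i$ and $S'_i$ as $e$-arrays with one point in direction $l$, and let $A'$ be given by \ref{o:mark}.

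For $\alpha\in W_l$ let $\gamma_\alpha=\sup\{\zeta_{r-1}(w)+1:w_l\leq\alpha\}$. These ordinals increase with $\alpha$, and they stay fixed when we shrink $W$ further. If $w_l\leq\alpha$ then $p_w\in\ba_{\gamma_\alpha}$. If $w_l>\alpha$, then by (3) the support of $p_w$ misses $[\beta,\gamma_\alpha)$.

Consider points $\alpha'<\alpha''<\alpha$ of $W_l$, a box in the slice at $\alpha$ having the shape of a slice of $A$, and a subset $Y$ of this box. Shrink $W$ so that the truth of
\begin{equation} \label{e:stable}
\pi_{\gamma_{\alpha'}}(p_Y)=\pi_{\gamma_{\alpha''}}(p_Y)
\end{equation}
depends only on the position of $Y$ in its box. Then (\ref{e:stable}) always holds. Otherwise, fixing $Y$ in a slice $\alpha$ with uncountably many predecessors, we would get an uncountable strictly decreasing well-ordered sequence in $\ba$, contrary to the c.c.c.

Let $\alpha_*$ be the least point of $W_l$, let $\gamma=\gamma_{\alpha_*}$, and delete $\alpha_*$. What remains is a family over $\gamma$ with profile $\tau$, and $p_w\rstr\gamma=p_w\rstr\beta$. Let $X$ be a subset of a box of the shape of $A$, and let $Y_0,\dots,Y_{q-1}$ be its parts in the slices at $\alpha_0<\dots<\alpha_{q-1}$. We claim that
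\begin{equation} \label{e:product}
\pi_\gamma(p_X)=\bigcap_{i<q}\pi_\gamma(p_{Y_i}).
\end{equation}
For $0<j<q$ let $\ma=\bigcap_{i<j}p_{Y_i}$ and $\gamma'=\gamma_{\alpha_{j-1}}$. Then $\ma\in\ba_{\gamma'}$, so (\ref{e:stable}) gives $\pi_{\gamma'}(\ma\cap p_{Y_j})=\ma\cap\pi_\gamma(p_{Y_j})$. Applying $\pi_\gamma$ gives $\pi_\gamma(\ma\cap p_{Y_j})=\pi_\gamma(\ma)\cap\pi_\gamma(p_{Y_j})$. So (\ref{e:product}) follows by induction on $j$.

Shrink $W$ once more so that, for each $i$, either all or none of the sub-boxes of the shape of $S'_i$ reduce $S'_i$ to $S_i$, for the family over $\gamma$. We keep $W$ large enough to apply $S'_i\to_\tau S_i$ inside one slice. So all of them do.

Now identify $A'$ with any sub-box of the right shape. Let $\mathcal G$ be an ultrafilter on $\ba_\gamma$ containing $\bigcap_{w\in X'}p_w\rstr\gamma$. Mark a sub-box of $A'$ if its set $Y$ of filled cells satisfies $\pi_\gamma(p_Y)\in\mathcal G$. The union in (\ref{e:reduce}) is finite, so each copy of $S'_i$ contains a marked copy of $S_i$. By \ref{o:mark}, some copy $(V,X)$ of $A$ has all its slices marked. By (\ref{e:product}), $\pi_\gamma(p_X)\in\mathcal G$. As $\mathcal G$ was arbitrary,
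\[ \bigcap_{w\in X'}p_w\rstr\beta\ \leq\ \bigcup_X\pi_\gamma(p_X)\ \leq\ \bigcup_X\pi_\beta(p_X). \qedhere \]
\end{proof}

\begin{lemma} \label{l:omit}
If $\lambda\geq\beth_{\omega+\omega}$, then $\Ext(k+1,k)$ fails for $\de_\mct$.
\end{lemma}

\begin{proof}
By regularity choose finite sets $U_t\subseteq\lambda$, for $t<\lambda$, so that each $\alpha<\lambda$ belongs to almost all of them. For $w\in[\lambda]^{k+1}$ choose $C_w\subseteq\lambda$ with $\jj(C_w)=\mx_{w,1}$, and let $H_t=\{w\in[U_t]^{k+1}:t\in C_w\}$. Embedding each $U_t$ in $\NN$, we obtain an internal hypergraph $H$ and a copy $B$ of $\lambda$ in $\NN^*$. Since $\mx_{w,1}\notin\de_*$, we have $[B]^{k+1}\cap H=\emptyset$.

Suppose $G=\prod_tG_t/\de_\mct$ is as in $\Ext(k+1,k)$. We may assume that, for every $t$, $G_t\subseteq[U_t]^k$ and no $w\in H_t$ has $[w]^k\subseteq G_t$. Let $\ma_s=\jj(\{t:s\in G_t\})$ for $s\in[\lambda]^k$. Then $\ma_s\in\de_*$, and
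\begin{equation} \label{e:zero}
\mx_{w,1}\cap\bigcap_{s\in[w]^k}\ma_s=0\qquad\text{for all }w\in[\lambda]^{k+1}.
\end{equation}

For each $w$ choose a condition $p_w\leq\bigcap_{s\in[w]^k}\ma_s$, and list the domain of $p_w(0)$ without repetition as $z_0(w),z_1(w),\dots$. Color $w$ by the profile of $p_w$ above $1$, together with the sequence of values of $p_w(0)$ on this list. There are at most $2^{\aleph_0}$ colors. By \ref{f:er} there are sets $W_0<\dots<W_k$ of order type $\beth_\omega$ such that the color is constant on the box $W=\prod_lW_l$. Here we identify a cell with the set of its coordinates. Let $\tau$ be the common profile, and take $A'=(V',X')$ with $A'\to_\tau K_{k+1}$.

Shrink $W$ to a box of infinite size with two properties. First, all sub-boxes of the shape of $V'$ reduce $A'$ to $K_{k+1}$. Second, the truth of each of the equations $z_i(w)=z_{i'}(w')$ and $z_i(w)=w'$ depends only on the indices and the relative position of $w,w'$.

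If $w_l\neq w'_l$, then in a suitable pair with the same relative position, $w'_l$ can be moved without changing that position. Hence $z_i(w)=w'$ is impossible for $w\neq w'$. Similarly, if $z_i(w)=z_{i'}(w')$, then $z_{i'}$ does not depend on any coordinate in which $w$ and $w'$ differ. In that case $z_i(w)=z_{i'}(w)$, so $i=i'$. We conclude that the functions $p_w(0)$ are pairwise compatible, and that no cell other than $w$ lies in the domain of $p_w(0)$.

Identify $V'$ with a sub-box of $W$. By the last paragraph,
\[ \ma:=\bigcap_{w\in X'}p_w(0)\ \cap\bigcap_{w\in V'\setminus X'}\mx_{w,1} \]
is a nonzero element of $\ba_1$. By (\ref{e:reduce}), there is a copy $(V,X)$ of $K_{k+1}$ with $\ma\cap\pi_1(p_X)>0$, and hence $\ma\cap p_X>0$. Let $w$ be the hole of this copy. Then $\ma\leq\mx_{w,1}$. Each $s\in[w]^k$ is contained in some cell of $X$, so $p_X\leq\ma_s$. This contradicts (\ref{e:zero}).
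\end{proof}

\begin{theorem} \label{t:first} \
\begin{enumerate}
\item For every $k\geq1$ and $\lambda\geq\beth_{\omega+\omega}$, there is a regular ultrafilter on $\lambda$ which is good for a theory $T$ if and only if $T$ is low and $\cd(T)>k$.
\item If $T$ is low and $n>k\geq2$, then $T_{n,k}\tlf T$ if and only if $\cd(T)\leq k$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $\mct$ contain all low theories of clique dimension greater than $k$, up to renaming of symbols. By \ref{c:sat}, $\de_\mct$ is good for these, and only for low theories. If it were good for a theory of clique dimension at most $k$, then $\Ext(k+1,k)$ would hold by \ref{c:ext1} and \ref{c:ext2}, contrary to \ref{l:omit}.

(2) One direction is \ref{c:above}. If $\cd(T)>k$, the ultrafilter of (1) is good for $T$, and by \ref{c:dims} it is not good for $T_{n,k}$.
\end{proof}

\begin{concl} \label{c:chain}
Let $n>k\geq2$ and $n'>k'\geq2$. Then $T_{n,k}\tlf T_{n',k'}$ if and only if $k\geq k'$. Also $T_{n,k}\not\tlf T_\xm$ for every $\xm$.
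\end{concl}

\begin{proof}
By \ref{t:first}(2), \ref{c:glue} and \ref{c:dims}.
\end{proof}

\begin{rmk}
\emph{The cardinal in \ref{t:first}(1) is larger than the $\aleph_\omega$ which suffices in \cite{MS1218} for the particular theories $T_\xm$. On the other hand, $T_{n,k}$ and $T_{k+1,k}$ have the same good ultrafilters. So every non-saturation result for $T_{k+1,k}$ holds for all $T_{n,k}$ at the same cardinal; compare \cite[Remark 5.4]{MS1218}.}
\end{rmk}

\section{Second direction} \label{s:second}

We now drop Convention \ref{conv:k}. If $\mct$ is countable, only countably many functions $F$ can arise in Claim \ref{c:rate}. We choose the graphs $E_i$ so that $T_\xm$ requires a faster function than all of these.

\begin{claim} \label{c:graph}
Let $s\geq1$, $\delta\in(0,1)$ and $q\geq4s/\delta$. For all large $m$ there is a graph on $m$, with a loop at each vertex, such that:
\begin{enumerate}
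\item every set of at most $s$ vertices has more than $s$ common neighbors;
\item every vertex has fewer than $\delta m$ neighbors;
\item every vertex has at most $s$ neighbors in $\{0,\dots,q-1\}$.
\end{enumerate}
\end{claim}

\begin{proof}
Make the following choices independently. Join each vertex $v\geq q$ to a uniformly random $s$-subset of $\{0,\dots,q-1\}$. Join each two distinct vertices $v,v'\geq q$ with probability $\delta/2$. Add the loops and no other edges. Then (3) holds.

Given a set of at most $s$ vertices, each $v\geq q$ outside it is a common neighbor with probability at least $(\delta/2)^s/\binom qs$, and these events are independent. Each degree is a sum of independent indicators, with expectation at most $\delta m/2+s+1$. By Chernoff's bound, each instance of (1) or (2) fails with probability exponentially small in $m$. There are only polynomially many instances.
\end{proof}

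\begin{lemma} \label{l:tm}
Let $\mct$ be a countable set of low theories. There are $\bar m,\bar E$ such that, for every parameter $\xm=\xm[\bar m,\bar E,\xi]$ and every uncountable $\lambda$, the ultrafilter $\de_\mct$ on $\lambda$ is not good for $T_\xm$.
\end{lemma}

\begin{proof}
The function $F_{\zeta,\ell}$ depends only on a theory in $\mct$ and a certificate. So we can list all finite compositions of such functions, including the identity, as $\langle F_j:j<\omega\rangle$, independently of $\lambda$.

Choose level $0$ as in \cite{MS1167}, and put $q_0=1$. At level $i\geq1$, with $s_i$ and $\delta_i$ determined by the earlier levels, choose $q_i\geq4s_i/\delta_i$ so that
\[ q_i\geq F_j(s_i+1)\quad\text{for all }j\leq i. \]
Take $m_i$ sufficiently large and $E_i$ from \ref{c:graph}. Then (\ref{e:level}) holds.

Let $M\models T_\xm$ be $\aleph_0$-saturated. For $\alpha<\omega_1$ and $i<\omega$, partition $\lambda$ into sets $C_{\alpha,i,v}$, for $v<q_i$, with $\jj(C_{\alpha,i,v})\geq\mx_{(\alpha,i),v}$. Let $a_\alpha[t]$ be an element of $\mathcal P^M$ whose leaf has value $v$ at level $i$ when $t\in C_{\alpha,i,v}$.

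The set $\{R(x,a_\alpha):\alpha<\omega_1\}$ is finitely satisfiable in $M^\lambda/\de_\mct$. Indeed, let $u\subseteq\omega_1$ be finite and nonempty. At each level $i\geq|u|$, the leaves of the $a_\alpha[t]$ with $\alpha\in u$ take at most $s_i$ values, and these have a common neighbor. At the finitely many earlier levels, they all take the value $0$ for almost all $t$, by the choice of $\de_1$.

Suppose $b$ realizes this set, and let $\mb_\alpha=\jj(\{t:M\models R(b[t],a_\alpha[t])\})\in\de_*$. Choose conditions $p_\alpha\leq\mb_\alpha$, and let $S$ and $F=F_j$ be given by \ref{c:rate}. Shrinking $S$, we find $i_0\geq1$ such that no $p_\alpha(0)$ with $\alpha\in S$ has in its domain a pair $(\alpha',i)$ with $i\geq i_0$.

Choose $i\geq\max(i_0,j)$ with $\xi(i)=1$, and distinct $\alpha_v\in S$ for $v<q_i$. Then
\[ \ma:=\bigcap_{v<q_i}\big(p_{\alpha_v}(0)\cap\mx_{(\alpha_v,i),v}\big)>0. \]
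As $q_i\geq F(s_i+1)$, there is $L\subseteq q_i$ of size $s_i+1$ with $\ma\cap\bigcap_{v\in L}\mb_{\alpha_v}>0$. So there is an index $t$ such that, for all $v\in L$, we have $t\in C_{\alpha_v,i,v}$ and $R(b[t],a_{\alpha_v}[t])$. The value of the leaf of $b[t]$ at level $i$ is then adjacent to every member of $L$. This contradicts \ref{c:graph}(3).
\end{proof}

\begin{theorem} \label{t:second}
A theory $T$ satisfies $T_\xm\tlf T$ for every parameter $\xm$ if and only if $T$ is not low.
\end{theorem}

\begin{proof}
If $T$ is low, apply \ref{c:sat} and \ref{l:tm} with $\mct=\{T\}$. The converse was known: a theory which is not low is unstable, so Fact \ref{f:uf} applies.
\end{proof}

\begin{concl} \label{c:nomax}
Every low theory is strictly below another low theory in Keisler's order.
\end{concl}

\begin{proof}
Given $T$, choose $\xm$ with $T_\xm\not\tlf T$. The disjoint union of $T$ and $T_\xm$ lies above both, so it is strictly above $T$. It is simple, and each of its formulas is a finite disjunction of conjunctions of formulas from the two parts. If enough instances along an indiscernible sequence are consistent, then many instances of one disjunct are consistent. Lowness of the two parts then makes that disjunct consistent along the whole sequence. So the union is low.
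\end{proof}

\begin{rmk}
\emph{Question 8.2 of \cite{MS1218} asks for a maximal theory among the ``$<\infty$'' theories, those which can be handled on a Boolean algebra with a small chain condition. Discussion 7.5 there notes that these theories are low. By \S \ref{s:sat}, every low theory can be handled on a c.c.c.\ algebra, for every $\lambda$. So the two classes coincide, and by \ref{c:nomax} the answer is negative.}
\end{rmk}

\section{Some open questions} \label{s:open}

\begin{qst}
Is it true for every theory $T$, low or not, that $T_{n,k}\tlf T$ if and only if $\cd(T)\leq k$?
\end{qst}

One direction holds in general, by \ref{c:above}. The other is not accessible to our construction. If $T$ is not low, an ultrafilter witnessing $T_{n,k}\not\tlf T$ must be flexible and not good. A c.c.c.\ construction of the present kind never gives a flexible ultrafilter, by \ref{f:sep}(2). Separating flexibility from goodness in ZFC is a problem going back to Dow \cite{Dow}. In particular, we do not decide whether $T_{n,k}\tlf T_{\operatorname{feq}}$, which is Question 8.1 of \cite{MS1218}.

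\begin{qst}
For a given $k$, what is the least $\lambda$ for which the conclusion of Theorem $\ref{t:first}(1)$ holds?
\end{qst}

\begin{thebibliography}{99}

\bibitem{BYC} I. Ben Yaacov and A. Chernikov, \emph{An independence theorem for $\mathrm{NTP}_2$ theories}, J. Symbolic Logic 79 (2014).

\bibitem{Buechler} S. Buechler, \emph{Lascar strong types in some simple theories}, J. Symbolic Logic 64 (1999).

\bibitem{CPT} A. Chernikov, D. Palac\'in and K. Takeuchi, \emph{On $n$-dependence}, Notre Dame J. Formal Logic 60 (2019); arXiv:1411.0120.

\bibitem{Dow} A. Dow, \emph{Good and OK ultrafilters}, Trans. Amer. Math. Soc. 290 (1985).

\bibitem{EHMR} P. Erd\H{o}s, A. Hajnal, A. M\'at\'e and R. Rado, \emph{Combinatorial Set Theory: Partition Relations for Cardinals}, North-Holland, 1984.

\bibitem{Hr} E. Hrushovski, \emph{Pseudo-finite fields and related structures}, in Model Theory and Applications, Quad. Mat. 11 (2002).

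\bibitem{Keisler} H. J. Keisler, \emph{Ultraproducts which are not saturated}, J. Symbolic Logic 32 (1967).

\bibitem{Ma1} M. Malliaris, \emph{Hypergraph sequences as a tool for saturation of ultrapowers}, J. Symbolic Logic 77 (2012).

\bibitem{Ma2} M. Malliaris, \emph{Independence, order, and the interaction of ultrafilters and theories}, Ann. Pure Appl. Logic 163 (2012).

\bibitem{MS999} M. Malliaris and S. Shelah, \emph{A dividing line within simple unstable theories}, Adv. Math. 249 (2013); arXiv:1208.2140.

\bibitem{MS1050} M. Malliaris and S. Shelah, \emph{Keisler's order has infinitely many classes}, Israel J. Math. 224 (2018), 189--230.

\bibitem{MS1149} M. Malliaris and S. Shelah, \emph{A separation theorem for simple theories}, Trans. Amer. Math. Soc. 375 (2022).

\bibitem{MS1167} M. Malliaris and S. Shelah, \emph{Keisler's order is not simple (and simple theories may not be either)}, Adv. Math. 392 (2021); arXiv:1906.10241.

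\bibitem{MS1206} M. Malliaris and S. Shelah, \emph{New simple theories from hypergraph sequences}, Model Theory 3 (2024); arXiv:2108.05526.

\bibitem{MS1218} M. Malliaris and S. Shelah, \emph{Some simple theories from a Boolean algebra point of view}, arXiv:2108.05314.

\bibitem{NR} J. Ne\v{s}et\v{r}il and V. R\"odl, \emph{Partitions of finite relational and set systems}, J. Combin. Theory Ser. A 22 (1977).

\bibitem{Scow} L. Scow, \emph{Characterization of NIP theories by ordered graph-indiscernibles}, Ann. Pure Appl. Logic 163 (2012); arXiv:1106.5153.

\bibitem{Sh93} S. Shelah, \emph{Simple unstable theories}, Ann. Math. Logic 19 (1980).

\bibitem{SU} S. Shelah and D. Ulrich, \emph{$\leq_{SP}$ can have infinitely many classes}, arXiv:1804.08523.

\bibitem{U1} D. Ulrich, \emph{Low is a dividing line in Keisler's order}, arXiv:1704.01537.

\bibitem{U2} D. Ulrich, \emph{Cardinal characteristics of models of set theory}, arXiv:1811.05444.

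\bibitem{U3} D. Ulrich, \emph{Amalgamation and Keisler's order}, arXiv:1811.09902.

\bibitem{Wagner} F. O. Wagner, \emph{Simple Theories}, Kluwer, 2000.

\end{thebibliography}

\end{document}
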